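\documentclass[a4paper,12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{df}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\newcommand\mb{\mathbb}
\newcommand\mc{\mathcal}
\newcommand\C{\mb{C}}
\newcommand\Qb{\overline{\mb{Q}}}
\newcommand\Oc{\mc{O}}
\newcommand\Oh{\widehat{\mc{O}}}
\newcommand\Sh{\widehat{S}}
\newcommand\Vh{\widehat{V}}
\newcommand\Th{\widehat{\Theta}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\title{Classification of curves of infinite Ueda type with transcendental normal bundle in projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\textbf{Abstract:}
We classify the embeddings of infinite Ueda type of a smooth curve $C$ in complex projective surfaces, for all normal bundles outside an explicit countable subset of $\Pic^0(C)$.
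Either $C$ is disjoint from a numerically proportional divisor, on the surface or on a double cover, or the embedding is pulled back from the plane blown up at nine points of a cubic.
For these normal bundles, this gives an algebraic answer to Hartshorne's question of when the complement of $C$ is Stein.
We also show that in genus $g\geq 2$, every formal equivalence between projective neighborhoods with such a normal bundle is birational up to double covers.
The proofs treat $\C$ as the algebraic closure of a function field and use the relative Manin--Mumford theorem.
\end{quote}

\section{Introduction}

\subsection{General setting}

Let $C$ be a smooth connected compact curve in a smooth complex surface $S$, with $C\cdot C=0$.
Its normal bundle $N$ is unitary flat.
Following Ueda \cite{ueda}, the embedding is of \emph{infinite type} if this structure extends to all orders, that is, if $C$ has local formal equations $y_i$ with $y_j=\lambda_{ji}y_i$ for constants $\lambda_{ji}$ of modulus $1$.
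Otherwise it is of \emph{finite type}, and Ueda proved that $S\setminus C$ is then strongly pseudoconvex when $S$ is compact.

In genus $g\geq 2$ there are a great many such neighborhoods.
Claudon, Loray, Pereira and Touzet showed that they all carry formal foliations \cite{clpt}.
Thom used these foliations to classify generic formal neighborhoods with trivial normal bundle, and found infinite dimensional moduli \cite{thom}.
We are concerned with the neighborhoods which occur in projective surfaces, and with two questions about them.

The first is to decide which ones are of infinite type.
It underlies Hartshorne's question \cite[Problem VI.3.4]{hartshorne}: if $C$ meets every other curve of $S$, is $S\setminus C$ Stein?
When $N$ is torsion, the type is infinite exactly when a multiple of $C$ is a fiber of a fibration \cite{ueda,neeman}.
When $N$ is not torsion and $g=1$, the type is always infinite.
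The main example is the plane blown up at nine points of a cubic, where Chen, Filip, Sun, Tosatti and Zhang recently proved that the complement is never Stein \cite{cfstz}.
When $N$ is not torsion and $g\geq 2$, there are examples coming from logarithmic forms (see \cite[section 4]{clpt}, after Ogus \cite{ogus}), but to our knowledge there is no classification.

The second question is whether the formal neighborhood determines the surface.
Pereira and Thom proved that it determines the birational class when $N$ is trivial and $C$ is not a fiber \cite{pt}.
For elliptic curves with non-torsion normal bundle, Filip and Tosatti found projective neighborhoods which are formally but not analytically equivalent \cite{ft}.

We answer both questions for all normal bundles outside a countable set.

\subsection{Notations}

From now on, $S$ is smooth and projective.
We write $I$ for the ideal of $C$, $C_l$ for the subscheme defined by $I^{l+1}$, and $\Sh=(C,\Oh)$ for the completion of $S$ along $C$.
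By GAGA on each $C_l$, global formal objects can be studied in the Zariski topology.
A \emph{formal meromorphic function} is locally a quotient of two sections of $\Oh$.
Those which are algebraic over $\C(S)$ form a field $\mc{A}(S)$.

A \emph{split double cover} is a smooth projective surface with a morphism of degree $2$ to $S$ which is \'etale over a neighborhood of $C$, and in which the preimage of $C$ consists of two disjoint copies of $C$.

\begin{df}
Let $k\subset\C$ be an algebraically closed subfield.
A line bundle $N\in\Pic^0(C)$ is \emph{$k$-constant} if there are an abelian variety $A$ over $k$ and a homomorphism $A_\C\rightarrow\Pic^0(C)$ sending a point of $A(k)$ to a positive power of $N$.
We call $N$ \emph{arithmetic} if it is $\Qb$-constant, and \emph{transcendental} otherwise.
\end{df}

On any curve, the arithmetic line bundles form a countable set containing the torsion ones.
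If no nonzero abelian subvariety of $\Pic^0(C)$ can be defined over $\Qb$, as is the case for a very general curve, then every non-torsion $N$ is transcendental.

\subsection{Results}

\begin{thm}
\label{thm_classif}
Let $C$ be a smooth curve in a smooth projective surface $S$, with $C\cdot C=0$ and transcendental normal bundle.
The following are equivalent:
\begin{itemize}
\item[(a)] the embedding is of infinite type;
\item[(b)] $C$ is a leaf of a regular formal foliation with abelian holonomy;
\item[(c)] at least one of the following holds:
\begin{itemize}
\item[(1)] there is a nonzero effective divisor $D$ disjoint from $C$ with $D\cdot D=0$;
\item[(2)] $S$ has a split double cover;
\item[(3)] there is a dominant rational map $S\dashrightarrow Y$, regular along $C$, to the blow-up $Y$ of $\mb{P}^2$ at nine (possibly infinitely near) points of a smooth cubic, such that the strict transform of the cubic pulls back near $C$ to a positive multiple of $C$.
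\end{itemize}
\end{itemize}
\end{thm}

Condition (a) involves a unitary structure and infinitely many obstructions, whereas (c) is algebraic.
Together with \cite{ueda} and \cite{cfstz}, the theorem gives the following answer to Hartshorne's question.

\begin{cor}
\label{cor_stein}
Under the same assumptions, $S\setminus C$ is Stein if and only if $C$ meets every other curve and neither (2) nor (3) holds.
\end{cor}

Among nine-point blow-ups, those carrying a Halphen pencil are dense.
The next statement, which has no transcendence assumption, describes the families with this behavior.

\begin{cor}
\label{cor_families}
Let $(S_t,C_t)$ be a smooth projective family of pairs over an irreducible complex variety.
Suppose that, for a Zariski dense set of parameters, a multiple of $C_t$ is a fiber of a fibration of $S_t$.
Then either all the normal bundles are torsion, or the very general member satisfies (c).
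\end{cor}

When $N$ is not torsion, we will see that a split double cover is birationally unique.
We let $\tilde S$ be this cover if it exists, and $\tilde S=S$ otherwise.

\begin{thm}
\label{thm_equiv}
Let $C$ be a curve of genus $g\geq 2$ embedded in two smooth projective surfaces $S,S'$ with a transcendental normal bundle of degree zero.
Then every formal equivalence $\Sh\rightarrow\Sh'$ is induced by a birational map $\tilde S\dashrightarrow\tilde S'$ which is an isomorphism near $C$.
In particular, it converges.
\end{thm}

No Diophantine condition is needed, and the type may be finite or infinite.
Neither theorem covers arithmetic normal bundles; we come back to this in section \ref{sec_remarks}.

The proofs go in three steps.
In section \ref{sec_algebraic}, we view $S$ as the generic member of a one-parameter family in which $N$ varies.
We show that a formal function is algebraic as soon as its Taylor coefficients have poles at only finitely many parameters, with orders growing at most linearly.

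In section \ref{sec_poles}, we study these poles for closed formal forms and for formal maps.
Their orders always grow at most linearly, and with finitely many exceptions they occur at resonant parameters, where in particular $N$ becomes torsion.
Poles at torsion parameters are also the source of the divergence found in \cite{ft}.

In sections \ref{sec_classif} and \ref{sec_equiv}, we count resonances.
For closed forms, the relative Manin--Mumford theorem leaves finitely many of them, unless $\Sh$ is a finite cover of a formal neighborhood of an elliptic curve.
In that case we show that the cover itself is algebraic, which leads to (3).

\section{Algebraic formal functions}
\label{sec_algebraic}

\subsection{Double covers}

The link between $\mc{A}(S)$ and covers which are \'etale along $C$ is classical (cf. \cite{gieseker}).
We use it in the following form.

\begin{lem}
\label{lem_model}
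Let $\Vh$ be the completion of a smooth surface along a smooth projective curve, and $Y$ an integral projective surface.
Let $\iota:\Vh\rightarrow Y$ be a morphism which is injective on points and surjective on complete local rings.
Then $\iota$ lifts to an isomorphism from $\Vh$ to the completion of the normalization of $Y$ along a curve contained in its smooth locus.
\end{lem}

\begin{proof}
For dimension reasons, the local rings of $Y$ inject into those of $\Vh$.
The latter are integrally closed, so $\iota$ lifts to the normalization.
The complete local rings of a normal surface are two-dimensional domains, so their surjections onto those of $\Vh$ are isomorphisms.
\end{proof}

\begin{lem}
\label{lem_double}
Suppose that $N$ is not torsion.
Then either $\mc{A}(S)=\C(S)$, or $\mc{A}(S)$ is the function field of a split double cover.
\end{lem}

\begin{proof}
Let $L\subset\mc{A}(S)$ be a finite extension of $\C(S)$ and $S_L$ the normalization of $S$ in $L$.
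The map $\Sh\rightarrow S$ lifts to $S_L$, and by lemma \ref{lem_model} the map $S_L\rightarrow S$ is \'etale along a copy $C'$ of $C$.
It remains to show that its degree is at most $2$.

Let $X$ be an equivariant resolution of the Galois closure, with group $G$, and let $D_1,\ldots,D_m$ be the connected components of the pull-back of $C$ to $X$, with $D_1$ lying over $C'$.
The projection formula gives $D_j^2=0$, so the $D_j$ are numerically proportional by the Hodge index theorem.
Three disjoint connected effective divisors with proportional classes lie in fibers of a fibration \cite{totaro,pereira}.
If $m\geq 3$, then $D_1$ is therefore a rational multiple of a fiber, and $N$ is torsion.
Hence $m\leq 2$.

Along $D_1$, the elements of $L$ are pull-backs of meromorphic functions on $\Sh$, so they are fixed by the stabilizer of $D_1$.
This stabilizer has index at most $2$ in $G$.
\end{proof}

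Conversely, the function field of any split double cover embeds in $\mc{A}(S)$.
Thus $\mc{A}(S)=\C(\tilde S)$.

\begin{lem}
\label{lem_residue}
Suppose that $N$ is not torsion.
Let $\omega$ be a closed section of $\Omega^1(\log C)$ on $\Sh$, with residue $1$ and with coefficients in $\mc{A}(S)$.
Then (1) or (2) holds.
\end{lem}

\begin{proof}
If (2) fails, $\omega$ is a closed rational form on $S$ whose other polar curves are disjoint from $C$.
By the residue theorem, the class of $C$ is a linear combination of their classes.
Write $C\equiv D^+-D^-$, where $D^\pm$ are effective $\mb{Q}$-divisors disjoint from $C$, without common component.
Then $D^+\neq 0$ and $0=(D^+)^2-2D^+\cdot D^-+(D^-)^2$.
All three terms are nonpositive, the squares by the Hodge index theorem, so $(D^+)^2=0$.
\end{proof}

\subsection{Choice of a parameter}

Unless otherwise stated, $N$ is from now on transcendental.

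\begin{lem}
\label{lem_field}
There is an algebraically closed subfield $k\subset\C$ such that $\C$ has transcendence degree $1$ over $k$ and $N$ is not $k$-constant.
\end{lem}

\begin{proof}
Let $H$ be the identity component of the Zariski closure of the group generated by $N$, and let $P\in H$ be a positive power of $N$.
Algebraic subgroups, polarizations and level structures of an abelian variety over $k$ do not change when scalars are extended to $\C$.
So $N$ is $k$-constant if and only if the pair $(H,P)$ can be defined over $k$.

Fix a polarization and a level $3$ structure on $H$.
Then $(H,P)$ is a complex point of the universal abelian variety over a fine moduli space defined over $\Qb$, and $N$ is $k$-constant if and only if this point is $k$-rational.
By assumption, one of its affine coordinates $s$ is transcendental.
Complete $s$ to a transcendence basis of $\C$, and take for $k$ the algebraic closure of the field generated by the other elements.
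\end{proof}

We fix such a field $k$; it is abstractly isomorphic to $\C$.
Any finite amount of algebraic data over $\C$ is defined over a finite extension $K$ of $k(s)$, and $\C=\overline K$.
In each argument we choose $K$ large enough, and we regard $S$ and $C$ as varieties over $K$.

Write $K=k(B)$ with $B$ a smooth projective curve.
A \emph{model} is a smooth projective threefold $\mc{S}\rightarrow B$ with generic fiber $S$, in which the closure $\mc{C}$ of $C$ is smooth.
We write $\mc{N}$ for the normal bundle of $\mc{C}$, and $C_b$, $C_{b,l}$, $N_b$ for the specializations at $b\in B(k)$.
``Almost all $b$'' means all but finitely many.

A \emph{place} is a divisorial valuation $v$ of $K(C)$ over $k$ which is nontrivial on $K$.
By blowing up points, every place becomes a component of a fiber of $\mc{C}\rightarrow B$ in some model.
Almost all fibers $C_b$ are smooth, and the corresponding place is denoted by $b$.

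\begin{df}
A power series $\sum f_\nu t^\nu$ in finitely many variables with coefficients in $K(C)$ is \emph{convergent at $v$} if $|f_\nu|_v\leq\mu^{|\nu|+1}$ for some constant $\mu$.
It is \emph{integral at $v$} if $|f_\nu|_v\leq 1$ for all $\nu$.
It is \emph{Eisenstein} if it is convergent at every place and integral at almost all $b$.
\end{df}

Nonzero integers have absolute value $1$.
So these three classes are stable under sums, products, substitutions, derivation and integration in a variable, and the implicit function theorem (with a Jacobian of absolute value $1$ in the integral case).
Algebraic power series are Eisenstein, by Eisenstein's theorem.
A $K$-derivation $\partial$ of $K(C)$ is a rational vector field on $\mc{C}$, so $|\partial f|_v\leq\mu_v|f|_v$ for all $f$, with $\mu_b=1$ for almost all $b$.

Let $\Oh_{S,C}$ be the complete local ring of $S$ at the generic point of $C$.
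A \emph{chart} is a pair $(x,y)$ of elements of this ring such that $x|_C$ is nonconstant and $y$ generates $I$.
By Hensel's lemma, it gives a unique identification $\Oh_{S,C}=K(C)[[y]]$ sending $x$ to $x|_C$.
If $(x',y')$ is another chart and $\partial=d/d(x'|_C)$, the element written $\sum f_ny'^n$ in that chart becomes
\begin{equation}
\label{eq_chart}
\sum_{n,m}\frac{\partial^mf_n}{m!}\,(x'-x'|_C)^m\,y'^n
\end{equation}
in the chart $(x,y)$.
Hence, if $x'$ and $y'$ converge at $v$, the two charts have the same convergent elements at $v$; the reverse inclusion follows from the inverse function theorem.
The same holds for integrality at $b$, outside a finite set which only depends on $x|_C$, $x'|_C$ and $(y'/y)|_C$.

By default we use charts made of rational functions on $S$.
All elements of $\Oc_{S,C}$ are then Eisenstein, and the notion does not depend on the chart.

\subsection{A criterion of algebraicity}

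The next proof is a count of sections of the kind used in \cite{hartshorne_cd,bost,bm,cp}.
The required positivity comes here from the transcendence of $N$.

\begin{thm}
\label{thm_criterion}
Let $f$ be a formal meromorphic function on $\Sh$, defined over $K$ and regular at the generic point of $C$.
If $f$ is Eisenstein, then $f\in\mc{A}(S)$.
\end{thm}

\begin{proof}
Fix a model and let $F$ be a fiber of $\mc{C}\rightarrow B$.
We first claim that $Z-\mc{N}$ is not pseudo-effective for any vertical divisor $Z$.
Otherwise, both parts of its Zariski decomposition would be orthogonal to $F$.
The negative part would be vertical, and the positive part would be numerically proportional to $F$ by the Hodge index theorem.
A power of $\mc{N}$ twisted by a vertical divisor would then lie in $\Pic^0(\mc{C})(k)$, and $N$ would be $k$-constant.

Let $(x,y)$ be a rational chart and suppose that $s,x,y,f$ are algebraically independent over $k$.
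The $k$-space $W_m$ of polynomials of degree at most $m$ in these four functions has dimension $\binom{m+4}{4}$.

Locally along $C$, the four functions have a common denominator which does not vanish identically on $C$.
Let $\Delta$ be an effective horizontal divisor on $\mc{C}$ bounding the zeroes on $C$ of these denominators, for a finite covering.
Since the four functions are Eisenstein, there is an effective vertical divisor $Z$ such that their coefficients of order $n$ have vertical poles bounded by $(n+1)Z$.
We may assume that $Z$ also bounds the vertical poles of $y$, seen as a rational section of $\mc{N}^{-1}$.

Filter $W_m$ by the order of vanishing along $C$.
Taking leading terms embeds the $n$-th graded piece in
\[
H^0\big(\mc{C},\,m(\Delta+Z)+n(2Z-\mc{N})\big).
\]
By the claim, some ample class has negative intersection with $2Z-\mc{N}$.
So this space is zero for $n>cm$, where $c$ is a constant.
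For $n\leq cm$ its dimension is $O(m^2)$.
Thus $\dim W_m=O(m^3)$, a contradiction.
\end{proof}

\section{Poles of formal solutions}
\label{sec_poles}

\subsection{Gluing systems}

Take a finite affine covering $(U_i)$ of $C$ and rational charts $(x_i,y_i)$ which are \'etale coordinates of $S$ along $U_i$, so that $\Oh(U_i)=\Oc(U_i)[[y_i]]$.

\begin{df}
A \emph{gluing system} is a collection of $q$-tuples $\Psi_{ij}$ of Eisenstein elements of $\Oh(U_i\cap U_j)[[t_1,\ldots,t_q]]$ such that:
\begin{itemize}
\item $\Psi_{ij}(0)$ vanishes on $C$;
\item the matrices $\partial_t\Psi_{ij}(0)|_C$ define a vector bundle $\Theta$ on $C$, which is a successive extension of trivial line bundles and line bundles of negative degree.
\end{itemize}
A \emph{solution} is a collection of $h_i\in\Oh(U_i)^q$ vanishing on $C$, with $h_i=\Psi_{ij}(h_j)$.
\end{df}

If two solutions first differ at order $n$, their difference gives a nonzero section of $\Theta\otimes N^{-n}$, which is impossible.
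So there is at most one solution.
By Galois invariance, a solution over $\C$ is defined over $K$.

We will use two examples.
In both, the matrices $\partial_t\Psi_{ij}(h_j)$ define a vector bundle $\Th$ on $\Sh$, and we assume this below.

\medskip
\noindent\emph{Closed forms.}
Let $\omega$ be a closed section of $\Omega^1(\log C)$ on $\Sh$ with residue $1$.
It can be written uniquely as $\theta_i+dh_i$, where $h_i|_C=0$ and $\theta_i=dy_i/y_i+a_idx_i$ with $a_i\in\Oc(U_i)$.
The primitive $h_{ij}$ of $\theta_j-\theta_i$ vanishing on $C$ is Eisenstein.
So $(h_i)$ solves the gluing system $\Psi_{ij}(t)=t+h_{ij}$, and $\Th=\Oh$.

\medskip
\noindent\emph{Formal maps.}
Let $\varphi:\Sh\rightarrow Y$ be a morphism to a smooth surface, and $E\subset Y$ a smooth curve of genus at least $1$ with $\varphi^*E=rC$, $r\geq 1$.
Take \'etale coordinates $(u_i,w_i)$ along $\varphi(U_i)$ with $E=\{w_i=0\}$, and write
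\[
\varphi^*u_i=a_i+h_i^1,\qquad \varphi^*w_i=\lambda_iy_i^r(1+h_i^2),
\]
with $a_i\in\Oc(U_i)$, $\lambda_i\in\Oc(U_i)^*$ and $h_i|_C=0$.
The Taylor expansions of $u_i$ and $w_i/w_j$ in the coordinates $(u_j,w_j)$ express $h_i$ as an Eisenstein series in $h_j$.
This is a gluing system with $\Th=\varphi^*T_Y(-\log E)$, and it depends on $\varphi$ only through the leading terms $\varphi|_C$ and $\lambda_i$.
In the same way, a retraction $\rho:\Sh\rightarrow C$ solves a gluing system with $\Th=\rho^*T_C$.

\subsection{Order of the poles}

The following lemma plays the role of Ueda's estimate for the coboundary operator \cite{ueda}.
It says that there are no small divisors at a place.

Fix a model, a point $b\in B$ with uniformizer $\tau$, and let $F$ be the fiber of $\mc{C}$ over $b$.
Extend $\Theta$ to a vector bundle $\mc{T}$ on $\mc{C}$.
Since $\mc{N}\cdot F=0$, Zariski's lemma gives a $\mb{Q}$-divisor $Z$ supported on $F$ such that $Z-\mc{N}$ has degree zero on each component of $F$.
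Put $\mc{L}_n=\mc{N}^{-n}(\lfloor nZ\rfloor)$.

\begin{lem}
\label{lem_greenberg}
There is an integer $j$ such that, for all $n\geq 1$, every section of $\mc{T}\otimes\mc{L}_n$ on $jF$ vanishes on $F$.
\end{lem}

\begin{proof}
Let $R=k[[\tau]]$ and choose $e\geq 1$ with $eZ$ integral.
By the exponential, the kernel of $\Pic(jF)\rightarrow\Pic(F_{\mathrm{red}})$ is a vector space.
So if $\mc{L}_e$ were torsion on every $jF$, a fixed power of it would be trivial on all of them.
By the theorem on formal functions, this power would have a nonzero section on $\mc{C}_R$, and $N$ would be torsion.
Hence $\mc{L}_e$ is not torsion on $j_0F$ for some $j_0$.

We have $\mc{L}_{n+e}=\mc{L}_n\otimes\mc{L}_e$ and $\mc{L}_e|_F$ is numerically trivial, so the $\mc{L}_n|_F$ form a bounded family.
For a sufficiently ample $\Oc(1)$, all the $\mc{L}_n$ are thus quotients of one bundle $\Oc(-1)^{\oplus p}$ on $\mc{C}_R$.
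Consider pairs made of an invertible quotient $\mc{L}$ of this bundle, with the Hilbert polynomial of $\Oc$, and a section of $\mc{T}\otimes\mc{L}$.
They are parametrized by an $R$-scheme $Q$ of finite type, which is a linear scheme over an open subset of a Quot scheme.
By Greenberg's theorem \cite{greenberg}, there is $j\geq j_0$ such that every point of $Q(R/\tau^j)$ agrees modulo $\tau^{j_0}$ with a point of $Q(R)$.

Suppose that $\mc{T}\otimes\mc{L}_n$ has a section on $jF$ which is nonzero on $F$.
We obtain a line bundle $\mc{L}$ on $\mc{C}_R$, isomorphic to $\mc{L}_n$ on $j_0F$, such that $\mc{T}\otimes\mc{L}$ has a nonzero section.
On the generic fiber $\mc{L}$ has degree zero, so it is trivial there by the assumption on $\Theta$.
Thus $\mc{L}$ is given by a divisor supported on $F$.

Now $\mc{L}_e^n$ and $\mc{L}_n^e$ also differ by such a divisor, so $\mc{L}_e^n\simeq\Oc(Z')$ on $j_0F$ with $Z'$ supported on $F$.
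This $Z'$ has degree zero on each component, hence is a rational multiple of $F$.
So $\mc{L}_e$ is torsion on $j_0F$, a contradiction.
\end{proof}

\begin{lem}
\label{lem_convergent}
A solution of a gluing system is convergent at every place.
\end{lem}

\begin{proof}
Choose a model in which the given place is a component of a fiber $F$, and in which the points of $\bigcup_i(C\setminus U_i)$ have disjoint closures.
The complements $\mc{U}_i$ of the closures of the sets $C\setminus U_i$ then cover $F$.

For a component $v$ of $F$ and a rational section $\sigma$ of $\mc{N}^{-n}$, put
\[
\|\sigma\|_v=2^{-(\mathrm{ord}_v\sigma+n\,\mathrm{mult}_vZ)/\mathrm{mult}_vF}.
\]
These norms are multiplicative, and $\|\tau\|_v=1/2$.
The norm of a cochain of $\Theta\otimes N^{-n}$ is the maximum over all its entries and all components $v$.
We claim that there is a constant $c\geq 1$, independent of $n\geq 1$, such that every $0$-cochain satisfies
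\begin{equation}
\label{eq_coboundary}
\|\sigma\|\leq c\,\|\delta\sigma\|.
\end{equation}
Up to factors independent of $n$, we may use the norms defined by the bundles $\mc{T}\otimes\mc{L}_n$.
Multiply $\sigma\neq 0$ by a power of $\tau$ to get $1/2<\|\sigma\|\leq 1$.
Each $\sigma_i$ is then regular on $\mc{U}_i$ near $F$.
If $\|\delta\sigma\|\leq 2^{-j}$, they glue to a section on $jF$ which is nonzero on $F$.
Lemma \ref{lem_greenberg} excludes this, which proves \eqref{eq_coboundary}.

Let $\sigma^{(n)}$ be the cochain formed by the terms of order $n$ of the $h_i$, and $a_n$ its norm.
By \eqref{eq_chart} and the ultrametric inequality, there is $\mu\geq 1$ with two properties.
First, when the term of order $l$ of $h_j$ is expanded in the chart $(x_i,y_i)$, its term of order $l+m$ has norm at most $\mu^ma_l$.
Second, the term of order $m$ in the coefficient of $t^\nu$ in $\Psi_{ij}$ has norm at most $\mu^{m+|\nu|}$.

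The part of order $n$ of the equation $h_i=\Psi_{ij}(h_j)$ expresses $\delta\sigma^{(n)}$ in terms of lower orders, so \eqref{eq_coboundary} gives
\[
a_n\leq c\,\max\ \mu^{m+p}a_{l_1}\cdots a_{l_p}.
\]
The maximum is taken over $m+l_1+\cdots+l_p=n$, with all $l_i\geq 1$, and with $m\geq 1$ or $p\geq 2$.
Put $\eta=1/(c\mu^2)$ and $\kappa=c\mu/\eta$.
For these $(m,p)$ we have $c(\mu/\kappa)^m(\mu\eta)^p\leq\eta$, so $a_n\leq\eta\kappa^n$ by induction.
\end{proof}

\subsection{Location of the poles}

Fix $l\geq 0$.
The bundle $\Th|_{C_l}$ specializes to $C_{b,l}$ for almost all $b$.
We call $b$ \emph{resonant at order $l$} if, for some $n\geq 1$, the bundle $\Th(-nC)$ has a section on $C_{b,l}$ which is nonzero on $C_b$.

\begin{lem}
\label{lem_integral}
If, for some $l$, only finitely many $b$ are resonant at order $l$, then the solution is Eisenstein.
\end{lem}

\begin{proof}
By lemma \ref{lem_convergent}, we only need integrality.
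Excluding finitely many $b$, we may assume that $\mc{S}$ and $\mc{C}$ are smooth over $b$, and that the covering, the charts and the filtration of $\Theta$ extend over $b$.
We may also assume that the $\Psi_{ij}$ and the $h_i$ modulo $I^{l+1}$ are integral at $b$, and that $N_b^m$ is nontrivial for $1\leq m\leq l$.

Suppose that the solution is not integral at $b$, and let $n>l$ be the first order at which this happens.
Write $h_i=h_i'+h_i''$, where $h'_i$ gathers the terms of order less than $n$.
Modulo $I^{n+l+1}$, which contains $I^{2n}$, we have
\[
h''_i-\partial_t\Psi_{ij}(h_j)\,h''_j=\Psi_{ij}(h'_j)-h'_i,
\]
and the right-hand side is integral.

For $0\leq l'\leq l$, multiply $(h_i'')$ modulo $I^{n+l'+1}$ by the least power of $\tau$ which makes it integral, and reduce modulo $\tau$.
This gives a nonzero section of $\Th(-nC)$ on $C_{b,l'}$.
Its leading term is a section of $\Theta\otimes N_b^{-n'}$ with $n\leq n'\leq n+l'$, so $N_b^{n'}$ is trivial.
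Taking $l'=0$ shows that $N_b^n$ is trivial.
Taking $l'=l$ then shows that $N_b^{n'-n}$ is trivial, so $n'=n$ and $b$ is resonant at order $l$.
\end{proof}

\section{Classification of curves of infinite type}
\label{sec_classif}

The group $\Pic^0(C_l)$ is an extension of $\Pic^0(C)$ by a vector group.
Let $\Gamma_l\subset\Pic^0(C_l)$ be the Zariski closure of the subgroup generated by $\Oc_S(C)|_{C_l}$, and $H_l$ its identity component.
The map $\Gamma_l\rightarrow\Gamma_0$ is onto, and its kernel is a vector group.
So the number $r$ of components of $\Gamma_l$ does not depend on $l$, and $\Oc_S(rC)$ generates a Zariski dense subgroup of $H_l$.
Since $N$ is not torsion, $\dim H_0\geq 1$.
We distinguish two cases according to the dimensions of the $H_l$.

\subsection{The case of dimension at least two}

We use the relative Manin--Mumford theorem, whose study was initiated by Masser and Zannier \cite{mz}, in the following form.

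\begin{quote}
\emph{Let $G$ be a commutative algebraic group over $K$ which is either an abelian variety of dimension at least $2$, or an extension of an elliptic curve by $\mb{G}_a$.
If $P\in G(K)$ generates a Zariski dense subgroup, then $P_b$ is torsion for only finitely many $b$.}
\end{quote}

For abelian varieties this is a special case of \cite[Theorem 1.1]{gh}.
For additive extensions it is due to Schmidt \cite{schmidt}; for constant groups, see also \cite{hindry}.

\begin{lem}
\label{lem_large}
Suppose that $\dim H_l\geq 2$ for some $l$.
Then every closed section $\omega$ of $\Omega^1(\log C)$ on $\Sh$ with residue $1$ has its coefficients in $\mc{A}(S)$.
\end{lem}

\begin{proof}
The group $H_l$ has a quotient $G$ of one of the two kinds above.
So $\Oc(C)$ is not torsion on $C_{b,l}$ for almost all $b$.
A section of $\Oc(-nC)$ on $C_{b,l}$ which is nonzero on $C_b$ vanishes nowhere, since $\deg N_b=0$.
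Hence the gluing system of $\omega$ has finitely many resonances at order $l$.
By lemma \ref{lem_integral}, the formal meromorphic functions $\omega(\partial_x)$ and $\omega(y\partial_y)$ are Eisenstein, and theorem \ref{thm_criterion} applies.
\end{proof}

\subsection{The elliptic case}

Suppose now that $\dim H_l=1$ for all $l$.
Then each $H_l$ maps isomorphically to the elliptic curve $H_0$.
Let $E$ be the dual of $H_0$ and fix a base point on $C$.
Since $C_l$ has only constant functions, there is a normalized Poincar\'e bundle on $C_l\times H_l$.
It defines a morphism $C_l\rightarrow E$, and these morphisms are compatible.
We obtain $p:\Sh\rightarrow E$ such that $p^*$ identifies $\Pic^0(E)$ with each $H_l$.

In particular, $\Oc_S(rC)=p^*M$ on $\Sh$ for some $M\in\Pic^0(E)$.
Let $V$ be the total space of $M$ and $\Vh$ its completion along the zero section $E$.
The canonical section of $\Oc_S(rC)$ lifts $p$ to a morphism
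\[
\phi:\Sh\rightarrow\Vh,\qquad \phi^*E=rC.
\]
It is finite and flat, of some degree $d$.
We regard functions on $\Vh$ as functions on $\Sh$, and write $\Tr$ for the trace of $\phi$.

The map $\phi$ solves a gluing system, so it is defined over $K$ and converges at every place.
It may have poles at infinitely many $b$.
The next lemma shows that almost all of them can be removed, one at a time, by changing coordinates on $\Vh$.

Fix a finite affine covering $(W_i)$ of $E$, with \'etale coordinates $u_i^0$ and linear fiber coordinates $w_i^0$ on $V|_{W_i}$.
Formal coordinates $(u_i,w_i)$ on $\Vh|_{W_i}$, defined over $K$, will be called \emph{adapted} if $u_i-u_i^0$ and $w_i/w_i^0-1$ vanish on $E$.

\begin{lem}
\label{lem_coordinates}
For almost all $b$, there are adapted coordinates whose pull-backs to $\Sh$ are integral at $b$.
\end{lem}

\begin{proof}
Exclude finitely many $b$, so that $S$, $C$, $E$, the finite map $p|_C$, the isomorphism $p^*M\simeq N^r$ and the initial coordinates have good reduction.
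We may also assume that $p^*:\Pic^0(E_b)\rightarrow\Pic^0(C_b)$ is injective, and that its image does not contain $N_b^m$ for $0<m<r$.
Integral functions are then sections of the completion of $\Oc_{\mc{S}}$ along $\mc{C}$, over $\Oc_{B,b}$.

For $n\geq 1$, put $P_n=M^{-n/r}$ if $r$ divides $n$, and $P_n=0$ otherwise.
The trace of $p|_C$ gives a splitting $p_*N^{-n}=P_n\oplus Q_n$ over $\Oc_{B,b}$, and
\begin{equation}
\label{eq_vanishing}
H^0(E_b,Q_n)=0.
\end{equation}
Indeed, if $N_b^{-n}$ has a nonzero section, it is trivial.
Then $r$ divides $n$ and $M_b^{n/r}$ is trivial, so the section comes from $P_n$.

We construct, by induction on $n\geq 1$, adapted coordinates $(u_i,w_i)$ and integral functions $\tilde u_i,\tilde w_i$ on $p^{-1}(W_i)$ such that
\[
u_i-\tilde u_i\in I^n,\qquad w_i/\tilde w_i-1\in I^n.
\]
For $n=1$, lift the leading terms; this is possible because the open sets are affine.
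Suppose the construction done at order $n$, and let $\Theta_0=T_V(-\log E)|_E$.
In the frame $(\partial_{u_i},w_i\partial_{w_i})$, the terms of order $n$ of the two differences form a section $\varepsilon_i$ of $\Theta_0\otimes p_*N^{-n}$ on $W_i$.
Write the changes of coordinates of $\Vh$ as
\[
u_j=\sum_m a_m(u_i)w_i^m,\qquad w_j/w_i=\sum_m c_m(u_i)w_i^m.
\]
Here $a_m,c_m$ are functions on $W_i\cap W_j$, extended by means of the \'etale coordinate $u_i$.

The functions $\tilde u,\tilde w$ satisfy the same relations modulo $I^n$.
By induction on $m$, it follows that $a_m$ and $c_m$ are integral for $rm<n$.
Comparing the terms of order $n$ then shows that $\varepsilon_j-\varepsilon_i$ is the sum of an integral section and of a section of $\Theta_0\otimes P_n$, the latter coming from $a_{n/r}$ and $c_{n/r}$.

So the component of $(\varepsilon_i)$ in $\Theta_0\otimes Q_n$ has an integral coboundary.
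If it were not integral, clearing its denominator would give a nonzero section of $\Theta_0\otimes Q_n$ on $E_b$.
This contradicts \eqref{eq_vanishing}, because $\Theta_0$ is an extension of $\Oc$ by $\Oc$.
We can therefore absorb this component in $(\tilde u_i,\tilde w_i)$, and the component in $\Theta_0\otimes P_n$ in $(u_i,w_i)$.
This gives the construction at order $n+1$.
In the $I$-adic limit, $u_i=\tilde u_i$ and $w_i=\tilde w_i$.
\end{proof}

\begin{lem}
\label{lem_trace}
For every $f\in\C(S)$ regular at the generic point of $C$, we have $\Tr f\in\mc{A}(S)$.
\end{lem}

\begin{proof}
We may assume that $f$ is defined over $K$.
Its trace is a formal meromorphic function, so by theorem \ref{thm_criterion} it suffices to show that it is Eisenstein.

Let $(u,w)$ be adapted coordinates over $W_1$, and write $w=\lambda y^r+\cdots$ with $\lambda\in K(C)^*$.
The functions $u|_C$ and $\lambda$ are the same for all adapted coordinates.
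Embed $K(C)$ in $\Oh_{S,C}$ by means of $u$, and put $z=y\,(w/\lambda y^r)^{1/r}$.
In the chart $(u,z)$, the subring $\Oh_{V,E}$ of $K(C)[[z]]$ is $K(E)[[\lambda z^r]]$, so
\[
\Tr\Big(\sum_n f_nz^n\Big)=r\sum_m\tr(f_{rm}\lambda^{-m})\,\lambda^mz^{rm},
\]
where $\tr$ is the trace from $K(C)$ to $K(E)$.
Moreover $|\tr a|_v\leq\max|a|_{v'}$, where $v'$ runs over the finitely many places which agree with $v$ on $K(E)$.

First take $(u,w)=(u_1^0,w_1^0)$.
The chart $(u,z)$ converges at every place by lemma \ref{lem_convergent}, so $\Tr f$ does too.
Next, for almost all $b$, take the coordinates of lemma \ref{lem_coordinates}.
The chart $(u,z)$ is then integral at $b$, we have $|\lambda|_b=1$, and the only place $v'$ is $b$ itself.
So $\Tr f$ is integral at $b$.
\end{proof}

\begin{lem}
\label{lem_quotient}
If $S$ has no split double cover, then $\Vh$ is the completion of a smooth projective surface $Y$ along $E$, and $\phi$ is induced by a dominant rational map $S\dashrightarrow Y$ which is regular along $C$.
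\end{lem}

\begin{proof}
By lemmas \ref{lem_double} and \ref{lem_trace}, the traces $\Tr f$ lie in $\C(S)$.
The fibers of $\phi$ define a morphism $\iota:\Vh\rightarrow\Sym^dS$, which is injective on points.
Let $e\in E$ and let $U\subset S$ be an affine open set containing $\phi^{-1}(e)$.
The ring of $\Sym^dU$ is generated by the functions $f(z_1)+\cdots+f(z_d)$ with $f\in\Oc(U)$, and $\iota$ pulls them back to the $\Tr f$.
Hence the Zariski closure $Y_0$ of the image of $\iota$ is integral, and its function field is contained in $\C(S)$.

Let $a$ be a function on $\Vh$ near $e$, and $\mathfrak{m}$ the maximal ideal of $e$.
There is $f\in\Oc(U)$ equal to $a/d$ on the finite scheme defined by $\mathfrak{m}^2\Oh$, and then $\Tr f\equiv a$ modulo $\mathfrak{m}^2$.
So $\iota$ is surjective on complete local rings, and $Y_0$ is a surface.

Apply lemma \ref{lem_model}, and let $Y$ be the minimal resolution of the normalization of $Y_0$.
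The inclusion $\C(Y)\subset\C(S)$ gives a rational map inducing $\phi$.
It is regular along $C$, since a rational function which is regular on a completion is regular.
\end{proof}

The last ingredient is known (cf. \cite{neeman}); we include a proof.

\begin{lem}
\label{lem_elliptic}
Let $E$ be an elliptic curve in a smooth projective surface $Y$, with a non-torsion normal bundle $M$ of degree zero.
After contracting $(-1)$-curves disjoint from $E$, either $Y$ is a $\mb{P}^1$-bundle and $E$ is one of two disjoint sections, or $Y$ is a nine-point blow-up of $\mb{P}^2$ and $E$ is the strict transform of a smooth cubic through the nine points.
\end{lem}

\begin{proof}
Contract such curves as long as possible.
A section of $mK_Y$, $m\geq 1$, vanishing at order $n$ on $E$ would give a nonzero section of $M^{-m-n}$.
So $Y$ is birationally ruled.

If $K_Y+E$ is not nef, it is negative on a $K_Y$-negative extremal ray.
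This ray is not spanned by a $(-1)$-curve, which would be disjoint from $E$, and $Y\neq\mb{P}^2$.
So $Y$ is a $\mb{P}^1$-bundle with $E$ as a section.
There is a disjoint section because $H^1(E,M^{-1})=0$.

If $K_Y+E$ is nef, the Hodge index theorem gives $K_Y+E\equiv\lambda E$, hence $K_Y^2=0$.
If $Y$ is rational, this is a $\mb{Q}$-linear equivalence, and restricting to $E$ gives $\lambda=0$.
A rational surface with $-K_Y$ nef and $K_Y^2=0$ is a nine-point blow-up of $\mb{P}^2$, and $E\in|-K_Y|$ is as stated.

Otherwise $Y$ is a $\mb{P}^1$-bundle over an elliptic curve, and $E$ is an \'etale multisection of degree at least $2$.
After base change to $E$, it splits into disjoint sections, whose normal bundles are translates of $M$, hence isomorphic to $M$.
Two disjoint sections have inverse normal bundles, so $M^2$ is trivial, a contradiction.
\end{proof}

\subsection{End of the classification}

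\begin{proof}[Proof of theorem \ref{thm_classif}]
Clearly (a) implies (b).

Assume (b).
The linear part of the holonomy is a flat structure on $N$, so its image is an infinite, finitely generated group.
Some element of the holonomy thus has a multiplier of infinite order.
It is formally linearizable, and its centralizer is then linear.
So the foliation has first integrals with $y_j=\lambda_{ji}y_i$, and $\omega=dy_i/y_i$ is a closed logarithmic form on $\Sh$ with residue $1$.

The existence of such a form implies (c).
If some $H_l$ has dimension at least $2$, this follows from lemmas \ref{lem_large} and \ref{lem_residue}.
Otherwise, if (2) fails, apply lemmas \ref{lem_quotient} and \ref{lem_elliptic}.
The nine-point case is (3).
In the ruled case, the second section pulls back to a nonzero nef effective divisor on $S$ which is disjoint from $C$.
Its square is zero by the Hodge index theorem, which is (1).

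Finally, assume (c).
In case (1), the Hodge index theorem gives positive integers $m,n$ such that $mC-nD$ has zero Chern class, so its line bundle is unitary flat.
Near $C$, we get local equations of $mC$ which differ by constants of modulus $1$, and their $m$-th roots give (a).
In case (2), apply this on the double cover, with $D$ the second copy of $C$.
In case (3), the normal bundle $M$ of the cubic $E$ is not torsion, so the groups $H^1(E,M^{-n})$ containing Ueda's obstructions vanish.
Pulling back the resulting formal equations of $E$ and taking roots gives (a).
\end{proof}

\begin{proof}[Proof of corollary \ref{cor_stein}]
If $C$ meets every other curve and (2) and (3) fail, the type is finite.
By \cite[Theorem 1]{ueda}, $S\setminus C$ is strongly pseudoconvex.
It contains no compact curve, so it is Stein.

Conversely, a Stein surface contains no compact curve, and we must exclude (2) and (3).
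In both cases, a power of $\Oc_S(C)$ is unitary flat on a neighborhood of $C$.
We have just seen this in case (2).
In case (3) it follows by pull-back from \cite[Theorem 1.1]{cfstz}, which states that the line bundle of a smooth anticanonical curve with zero self-intersection is unitary flat near that curve.
The norm of the canonical section then has compact Levi-flat level sets in $S\setminus C$.
A strictly plurisubharmonic function cannot attain a maximum on such a set, so $S\setminus C$ is not Stein.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor_families}]
Let $t$ be generic over a countable algebraically closed field of definition of the family.
If $N_t$ is torsion, so are all the normal bundles.
Suppose that $N_t$ is arithmetic and not torsion.
We may take the homomorphism $A_\C\rightarrow\Pic^0(C_t)$ injective, and spread it out over a variety dominating the base.
The normal bundle is then non-torsion on a dense open set, against the assumption.
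So we may suppose that $N_t$ is transcendental.

For each $l$, the existence of a closed section of $\Omega^1(\log C)|_{C_l}$ with residue $1$ is a constructible condition on the parameter, defined over the same field.
It holds when a multiple of the curve is a fiber, so it holds at $t$.
These sections form an inverse system of nonempty finite dimensional affine spaces, whose limit is nonempty.
We get a closed logarithmic form on $\Sh_t$ with residue $1$, and we have seen that this implies (c).
\end{proof}

\section{Formal equivalence of projective neighborhoods}
\label{sec_equiv}

Here the relative Manin--Mumford theorem is not needed: resonances can persist at all orders only if there is a transverse fibration.

\begin{proof}[Proof of theorem \ref{thm_equiv}]
Let $\varphi:\Sh\rightarrow\Sh'$ be a formal equivalence.
It suffices to prove that $\varphi^*\mc{A}(S')=\mc{A}(S)$.
Indeed, lemma \ref{lem_double} then gives a birational map $\tilde S\dashrightarrow\tilde S'$ inducing $\varphi$, and this map and its inverse are regular along $C$.

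The map $\varphi$ solves a gluing system with $\Th\simeq T_S(-\log C)$, and there is an exact sequence
\[
0\rightarrow\Oc_C\rightarrow\Theta\rightarrow T_C\rightarrow 0.
\]
We try to extend the subbundle $\Oc_C$ to a line subbundle of $\Th$.
The obstruction to passing from $C_{l-1}$ to $C_l$ lies in $H^1(C,T_C\otimes N^{-l})$.
An extension is unique if it exists, because $g\geq 2$ gives $H^0(C,T_C\otimes N^{-l})=0$.
The same statements hold on almost all $C_b$.

Suppose first that a nonzero obstruction appears at some order $l$.
It remains nonzero for almost all $b$.
A section of $\Th(-nC)$ on $C_{b,l}$ which is nonzero on $C_b$ restricts to a nowhere vanishing section of the subbundle $\Oc\otimes N_b^{-n}$, so it would provide an extension to $C_{b,l}$.
Hence there are finitely many resonances at order $l$.
By lemma \ref{lem_integral} and theorem \ref{thm_criterion}, $\varphi$ pulls back a rational chart of $S'$ to elements of $\mc{A}(S)$.
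These are algebraically independent, so $\varphi^*\mc{A}(S')=\mc{A}(S)$.

Suppose now that the subbundle extends to $\Sh$.
It is locally generated by a vector field $y(\partial_y+a\partial_x)$.
The formal foliation given by $\partial_y+a\partial_x$ is transverse to $C$, and its first integrals define a retraction $\rho:\Sh\rightarrow C$.
The gluing system of $\rho$ has $\Theta=T_C$, so it has no resonance at order $0$.
Thus $\rho$ is unique, and it is induced by a rational map $\tilde S\dashrightarrow C$.
This map is a morphism since $g\geq 1$, and $C$ is a section of it.

The relative canonical bundle $K_{\tilde S/C}$ restricts to $N^{-1}$ on $C$.
As in lemma \ref{lem_elliptic}, none of its positive powers has a nonzero section.
But some power has one when the general fiber has genus at least $1$ \cite{viehweg}.
So the fibers are rational, and contracting their components disjoint from $C$ turns $\tilde S$ into a $\mb{P}^1$-bundle.

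The same applies to $S'$, and $\varphi$ commutes with the retractions by uniqueness.
On each fiber, there is a unique M\"obius map with the same $2$-jet as $\varphi$ at the point of $C$.
These maps form an isomorphism $\psi$ between the two bundles.
Since $\varphi$ and $\psi$ have the same leading terms, they solve the same gluing system.
So $\varphi=\psi$, which is algebraic.
\end{proof}

\section{Concluding remarks}
\label{sec_remarks}

\subsection{About plane curves}

Let $C$ be a smooth plane curve of degree $d\geq 4$ whose Jacobian is simple and cannot be defined over $\Qb$.
Blow up any $d^2$ points of $C$ for which the resulting normal bundle is not torsion.
Then the type is finite, so the complement of $C$ is strongly pseudoconvex.

Indeed, on a rational surface (1) would make $N$ torsion, and (3) would give a nonconstant map from $C$ to an elliptic curve.
In case (2), the difference of the two copies of $C$ shows that $\Pic^0(\tilde S)\rightarrow\Pic^0(C)$ is nonzero.
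Holomorphic $1$-forms on $\tilde S$ are anti-invariant, so their wedge products descend to $S$ and vanish.
The Albanese image of $\tilde S$ is thus a curve dominated by $C$, hence isomorphic to $C$ by simplicity.
The involution acts by $-1$ on its $1$-forms, which is impossible since $C$ is not hyperelliptic.

\subsection{About global foliations}

Question 1.4 of \cite{clpt} asks whether a foliation on a projective manifold having a compact leaf with abelian holonomy is defined by a closed rational form after a generically finite cover.
Lemmas \ref{lem_large} and \ref{lem_double} give a positive answer on surfaces, with a cover of degree at most $2$, when the leaf has a transcendental normal bundle and its Jacobian contains no elliptic curve.

\subsection{About arithmetic normal bundles}

We expect both theorems to hold for all non-torsion normal bundles, but we have not proved this.
When $S$ and $C$ are defined over a number field, the natural substitute for $B$ is the spectrum of its ring of integers.
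The normal bundle then becomes torsion at every prime of good reduction.
In lemma \ref{lem_large}, the relative Manin--Mumford theorem would have to be replaced by a bound on the primes at which $N$ has small order, and we know of no bound strong enough.

\end{document}
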